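\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}
\title[Ruelle zeta function of a Kleinian group]{On the Ruelle zeta function of a Kleinian group and the periods of its conformal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of a triangulation whose edges follow the geodesic flow, we attach a finite complex of transfer operators to any oriented convex cocompact hyperbolic $3$-manifold of infinite volume. We use it to compute, up to sign, the leading term at the origin of the Ruelle zeta function. The answer involves the period matrix of the conformal boundary, the capacitance matrix of the ends, the Gram matrix of the $L^2$ harmonic forms and the torsion in homology. For any Schottky group of genus $g\ge2$ it reads $\pm(g-1)(4\pi s)^g\det\Im\B$. The formula extends the theorem of Fried to infinite volume and contains the formula of Kokotov, Korikov and Nenasheva for the Dirichlet-to-Neumann invariant of a planar domain. It also shows that, in contrast with closed hyperbolic manifolds, the order of vanishing is not a topological invariant: it jumps inside every quasi-Fuchsian space.
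\end{abstract}

\maketitle

\section{Introduction}

The behaviour at $s=0$ of the Ruelle zeta function
$$R(s)=\prod_{\gamma}\big(1-e^{-s\ell(\gamma)}\big),$$
where $\gamma$ runs over the primitive oriented closed geodesics of a hyperbolic manifold, has been studied since the work of Fried \cite{F1,F2}. He showed that for a closed oriented manifold the order of $R$ at the origin is a combination of Betti numbers, and he expressed the leading coefficient through the Reidemeister torsion. Manifolds with cusps were treated by Park \cite{Park}. For convex cocompact manifolds of infinite volume, the divisors of Selberg zeta functions were described through scattering theory by Patterson and Perry \cite{PP}, and through group cohomology by Bunke and Olbrich \cite{BO} (see also \cite{Olb}). The latter results concern orders of zeros rather than Taylor coefficients.

To our knowledge, the leading coefficient in infinite volume has been found only in dimension two. Let $\mathcal D$ be a compact oriented surface with boundary and with Euler characteristic $\chi<0$. Let $\mathcal N$ be its Dirichlet-to-Neumann map and let $R$ be the zeta function of the complete conformal hyperbolic metric on its interior. Guillarmou and Guillop\'e \cite{GG} proved that
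\begin{equation}\label{GG}
\frac{\det'\mathcal N}{|\partial\mathcal D|}=\frac1\chi\lim_{s\to0}(2\pi s)^{\chi-1}R(s).
\end{equation}
Recently Kokotov, Korikov and Nenasheva \cite{KKN} discovered that, for a planar domain with $g$ holes,
\begin{equation}\label{KKN}
\frac{\det'\mathcal N}{|\partial\mathcal D|}=2^g\det\Im\B,
\end{equation}
where $\B$ is a period matrix of the double of $\mathcal D$ (surfaces with connected boundary are considered in \cite{KK}). Together, (\ref{GG}) and (\ref{KKN}) tie a length spectrum to the periods of a Riemann surface, provided that this surface has an anti-holomorphic involution.

We show that this relation belongs to dimension three, where no symmetry is needed. The double of $\mathcal D$ is the conformal boundary of a hyperbolic $3$-manifold with the same closed geodesics, and we compute the leading term of $R$ for every convex cocompact hyperbolic $3$-manifold of infinite volume.

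Let $\Gamma\subset{\rm PSL}(2,\C)$ be a nontrivial torsion-free convex cocompact group, with limit set $\Lambda$ in the Riemann sphere $S$ and with $\Omega=S\setminus\Lambda\ne\varnothing$. Put $X=\Gamma\backslash\HH$ and $\Sigma=\Gamma\backslash\Omega$, so that $M=X\cup\Sigma$ is a compact manifold with boundary. Let $\Sigma_1,\dots,\Sigma_n$ be the components of $\Sigma$, let $g_i$ be their genera, and put $g=\sum g_i$ and $b=b_2(M)$. We need four invariants.
\begin{itemize}
\item The kernel of $H_1(\Sigma;\Z)\to H_1(M;\mathbb Q)$ is a primitive Lagrangian sublattice. We denote by $\B$ the $g\times g$ period matrix of $\Sigma$ in a symplectic basis of $H_1(\Sigma;\Z)$ whose $a$-cycles span this kernel.
\item The capacitance matrix is $\mathscr C_{ij}=\int_X du_i\wedge\star du_j$, where $u_i$ is the harmonic function on $X$ equal to $1$ on $\Sigma_i$ and to $0$ on $\Sigma\setminus\Sigma_i$.
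\item The space $H^1(M,\Sigma;\mathbb R)$ is that of the $L^2$ harmonic $1$-forms on $X$ (see \cite{MP}). We denote by $\mathscr G$ the $b\times b$ Gram matrix of a basis of $H^1(M,\Sigma;\Z)$, with $\det\mathscr G=1$ if $b=0$.
\item Let $L$ be the image of $H^1(M;\Z)$ in $H^1(\Sigma;\Z)$. We put
$$\tau=|{\rm Tors}\,H_1(M;\Z)|\cdot|{\rm Tors}\,(H^1(\Sigma;\Z)/L)|.$$
\end{itemize}

\begin{theorem}\label{main}
As $s\to0$,
\begin{equation}\label{MAIN}
R(s)=\pm\frac{(4\pi)^g\det\Im\B}{(\tau\det\mathscr G)^2}\,\det\Big(\frac{\mathscr C}{2\pi}-{\rm diag}(g_i-1)\Big)\,s^{g-2b}+O(s^{g-2b+1}).
\end{equation}
Thus the order of $R$ at $0$ equals $g-2b$ if the last determinant is nonzero, and is larger otherwise.
\end{theorem}

If $\Sigma$ is connected then $\mathscr C=0$, so the order is $g-2b$ whenever $g\ge2$. The simplest case already involves every compact Riemann surface of genus at least two, by Koebe's retrosection theorem.

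\begin{cor}\label{Schottky}
Let $\Gamma$ be any Schottky group of genus $g\ge2$, and take the curves that define it as the $a$-cycles of $\Sigma$. Then
$$R(s)=\pm(g-1)\,(4\pi s)^g\det\Im\B+O(s^{g+1}).$$
\end{cor}

For disconnected boundary the capacitances produce a new phenomenon.

\begin{cor}\label{QF}
Let $\Gamma$ be the quasi-Fuchsian group that uniformizes two marked Riemann surfaces $\Sigma_+$ and $\overline{\Sigma}_-$ of genus $g_0\ge2$. Let $\B_\pm$ be the period matrices of $\Sigma_\pm$ in a common canonical basis, and put $\kappa=\mathscr C_{11}/(2\pi(g_0-1))$. Then
$$R(s)=\pm\frac{2\kappa-1}{\kappa^2}\cdot\frac{\det(2\Im\B_+)\det(2\Im\B_-)}{|\det(\B_+-\overline{\B}_-)|^2}\,(2\pi s)^{2g_0-2}+O(s^{2g_0-1}).$$
In every genus, $\kappa$ takes all values in $(0,1]$. Hence the order of $R$ at $0$ is not constant on quasi-Fuchsian space: it exceeds $2g_0-2$ exactly when $\kappa=1/2$.
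\end{cor}

Jumps of the order were known for closed $3$-manifolds under perturbations to variable curvature \cite{CDDP}. In Corollary \ref{QF} the curvature stays equal to $-1$.

Two known results, neither of which is used in the proof, test all the constants in (\ref{MAIN}). First, let $\Gamma$ be the Fuchsian group of a planar domain $\mathcal D$ with $g\ge2$ holes. Then $M\cong\mathcal D\times[0,1]$, and the $a$-cycles are the doubles of arcs joining the boundary components, as in \cite{KKN}. Corollary \ref{Schottky} and (\ref{GG}) give exactly (\ref{KKN}). Second, for a cocompact Fuchsian group one has $\kappa=1$ and $\B_+=\B_-$, and Corollary \ref{QF} gives Fried's formula $R(s)\sim\pm(2\pi s)^{2g_0-2}$ from \cite{F2}.

We do not determine the sign in (\ref{MAIN}), and we do not treat cusps or higher dimensions.

Several ideas in the proof come from earlier work. Transfer operators on analytic forms are due to Ruelle \cite{Ruelle}. Their commutation with $d$ at $s=0$ was used to produce torsion by S\'anchez-Morgado \cite{SM}; see also \cite{JZ}. These two papers rely on Markov partitions of three-dimensional flows, which we replace by a triangulation. Reading a leading coefficient in a determinant line follows Chaubet and Dang \cite{CD}. The cohomology of $\Gamma$ with coefficients in hyperfunctions on $\Lambda$, and its study by Poisson transforms and Poincar\'e series, are taken from \cite{BO}. The appearance of curvature in a scattering operator is an instance of the results of \cite{GZ}.

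\section{A finite model of the limit set}

\subsection{Directed triangulations.}
We use the following form of Whitney's triangulation theorem (see \cite{BDG,DVW}). For each $m$ there is $\vartheta>0$ such that every closed Riemannian $m$-manifold has, for arbitrarily small $l$, a triangulation with simplices of diameter $O(l)$ and with the following property. For each vertex $v$, the map $w\mapsto\exp_v^{-1}w$ extends linearly to an embedding of the star of $v$ onto a neighbourhood of $0$ in the tangent space, and the image simplices have edges at most $l$ and altitudes at least $\vartheta l$. Comparing volumes, one sees that the valence of the vertices is bounded by some $\nu=\nu(m)$.

\begin{lemma}\label{tri}
Let $V$ be a unit vector field on a Riemannian manifold, let $Q$ be a compact subset, and let $\varepsilon>0$. There are a triangulation of a neighbourhood of $Q$ with simplices of diameter less than $\varepsilon$, an orientation $v\to w$ of its edges, and points $\hat v$ within $\varepsilon$ of its vertices $v$, such that:
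\begin{enumerate}
\item[(a)] the orientation orders the vertices of each simplex linearly;
\item[(b)] if $v\to w$, then $\hat v$ is joined to $\hat w$ by a curve of duration in $(0,\varepsilon)$ whose velocity is within $\varepsilon$ of $V$;
\item[(c)] for $v\in Q$, the subcomplex of the link of $v$ spanned by the vertices $w\to v$ has zero reduced integral homology (in particular, it is nonempty).
\end{enumerate}
\end{lemma}

\begin{proof}
The argument combines Thurston's jiggling \cite{Th} with the descending links of \cite{BB}. Let $\alpha$ be the $1$-form dual to $V$. Multiply lengths in $V^\perp$ by a large number $K$, embed a neighbourhood of $Q$ with the new metric in a closed manifold, and take a triangulation as above. The constants $\vartheta$ and $\nu$ do not depend on $K$.

Put $c=\vartheta/(2m)$ and $c'=c/(3\nu)$. For numbers $y_v\in[0,cl]$ put
$$F(v,w)=\alpha(\exp_v^{-1}w)+y_w-y_v.$$
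Choose the $y_v$ one at a time so that $|F(v,w)|\ge c'l$ for each neighbour $w$ treated before $v$. This is possible because the excluded values have measure at most $2\nu c'l<cl$. For fixed $K$, both $F(v,w)+F(w,v)$ and the sum of $F$ around a triangle are $O(l^2)$. So for small $l$ we may declare $v\to w$ when $F(v,w)>0$, and there are no directed triangles. This gives (a).

Let $\hat v$ be the image of $v$ under the flow of $V$ for time $y_v$. In normal coordinates at $v$ we have $\hat w-\hat v=F(v,w)V+V'+O(l^2)$, where $V'\perp V$ has length at most $l/K$ in the original metric. The segment from $\hat v$ to $\hat w$, run in time $F(v,w)$, satisfies (b) if we take first $K$ large and then $l$ small.

Finally, on the linear star of $v$ consider the piecewise linear function $f$ with $f(v)=0$ and $f(w)=F(v,w)$. The gradient of $f-\alpha$ is at most $mc/\vartheta=1/2$, so $f$ increases strictly along lines parallel to $V$. Near $0$, the cone $\{f\le0\}$ is therefore the region below a continuous graph, and its local homology at $0$ vanishes. Hence its intersection with the link is acyclic. This intersection deformation retracts onto the subcomplex in (c).
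\end{proof}

We shall use such a triangulation lifted to a covering space. Let $Y$ be a set of vertices over $Q$ such that $v\in Y$ whenever $u\to v\to w$ span a triangle and $u,w\in Y$. The union $|Y|$ of the open simplices whose last vertex lies in $Y$ is then locally closed. The finitely supported integral cochains on these simplices form a complex $\mathsf C(Y)$, which computes $H_c^*(|Y|;\Z)$. Property (c) says that each $\mathsf C(\{v\})$ is acyclic. Consequently,
\begin{equation}\label{nil}
\mathsf C(Y)\text{ is acyclic if $Y$ contains no infinite directed path.}
\end{equation}
Indeed, in this case only finitely many vertices can be reached within $Y$ from a given one. So $\mathsf C(Y)$ is a union of subcomplexes that have finite filtrations with quotients $\mathsf C(\{v\})$.

\subsection{Discs.}
Write a unit tangent vector of $\HH$ as $(x,\eta)\in\HH\times S$, where $\eta$ is its forward endpoint. Let $\rho_x$ be the visual metric on $S$ seen from $x$. In the upper half-space, with $x=(z,t)$, its density is
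$$\rho_x(\xi)=\frac{2t}{t^2+|z-\xi|^2}.$$
For $\xi\in S$ let $\varphi$ be the angle at $x$ between $\eta$ and $\xi$. For a closed convex set $C'\subset\HH$ having $\xi$ as an ideal point, let $r={\rm dist}(x,C')$. Along the geodesic flow, $\varphi'=\sin\varphi$ and $(\log\rho_x(\xi))'=\cos\varphi$. Moreover, the direction from $x$ to the nearest point of $C'$ makes an angle at most $\arcsin(1/\cosh r)$ with the direction to $\xi$. Therefore, if $\varepsilon$ is a small absolute constant, every curve whose velocity is within $\varepsilon$ of the geodesic vector field satisfies
\begin{equation}\label{mono}
\begin{gathered}
\varphi'\ge\tfrac1{20}\ \text{ if }\tfrac1{10}\le\varphi\le\tfrac12,\qquad
(\log\rho_x(\xi))'\ge\tfrac12\ \text{ if }\varphi\le\tfrac12,\\
r'\le-\tfrac12\ \text{ if }\varphi\le\tfrac12\text{ and }r\ge2.
\end{gathered}
\end{equation}

Let $C$ be the convex hull of $\Lambda$. Apply Lemma \ref{tri} to the geodesic vector field of $X$, with $Q$ the set of unit vectors within distance $10$ of $\Gamma\backslash C$, and lift the result to $\HH\times S$. We take $\varepsilon$ so small that all the functions $\varphi$ and $r$ vary by less than $1/100$ on each simplex together with its curves (b). The durations of these curves are bounded below, since there are finitely many edges modulo $\Gamma$. Functions at a vertex $v$ will be evaluated at $\hat v=(x_v,\eta_v)$.

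Let $D_v\subset S$ be the closed disc of radius $1/4$ about $\eta_v$ in the metric $\rho_{x_v}$. By (\ref{mono}),
\begin{equation}\label{nest}
v\to w\quad\Longrightarrow\quad D_w\subset{\rm int}\,D_v\ \text{ and }\ \rho_{x_w}>\rho_{x_v}\text{ on }D_w.
\end{equation}
For a simplex $\sigma$ with last vertex $v$ we put $D_\sigma=D_v$.

\begin{lemma}\label{stalk}
Let $C'\subset C$ be a closed convex set with ideal point $\xi$, and let $Y_a=Y_a(C',\xi)$ be the set of vertices with $\varphi\le1/a$ and $r<a$. Restriction to $\{\eta=\xi\}\cong\HH$, followed by extension by zero, is an isomorphism $H^*_c(|Y_4|;\Z)\to H^*_c(\HH;\Z)$.
\end{lemma}

\begin{proof}
If $Z\supset Z'$ are closed and $U\subset U'$ are open, then restriction and extension by zero give a map $H_c^*(Z\cap U)\to H_c^*(Z'\cap U')$, and these maps compose. We work in the space $\{\varphi<2/5,\ r<8\}$ and put $B_a=\{\varphi\le1/a,\ r<a\}$. By (\ref{mono}), in this space the condition $\varphi\le1/a$ on the last vertex defines a closed set, and the condition $r<a$ defines an open one ($a=4,6$). We obtain maps
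$$H_c^*(B_3)\to H_c^*(|Y_4|)\to H_c^*(B_5)\to H_c^*(|Y_6|)\to H_c^*(\HH).$$
Each $B_a$ is a bundle of closed discs over an open convex set, so $H_c^*(B_a)\to H_c^*(\HH)$ is bijective. The case $a=3$ gives surjectivity in the lemma.

The map $\mathsf C(Y_4)\to\mathsf C(Y_6)$ has kernel $\mathsf C(\{1/6<\varphi\le1/4,\ r<4\})$ and cokernel $\mathsf C(\{\varphi\le1/6,\ 4\le r<6\})$. Both are acyclic by (\ref{mono}) and (\ref{nil}). Hence $H_c^*(|Y_4|)\to H_c^*(B_5)$ is injective, and the case $a=5$ finishes the proof.
\end{proof}

\subsection{The complex of discs.}
Consider the $\Gamma$-invariant set of vertices
$$\mathcal V=\{v:\ D_v\cap\Lambda\ne\varnothing,\ {\rm dist}(x_v,C)<4\},$$
which is finite modulo $\Gamma$. Imposed on the last vertex, the first condition defines a subcomplex by (\ref{nest}), and the second defines an open subset of it by (\ref{mono}). For a locally closed set $Z$ let $\Z_Z$ be the constant sheaf on $Z$, extended by zero. Put
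$$\mathcal S^q=\bigoplus_\sigma\Z_{D_\sigma},$$
where $\sigma$ runs over the $q$-simplices with last vertex in $\mathcal V$. The simplicial coboundary, combined with restriction to smaller discs, makes $\mathcal S$ a complex of $\Gamma$-equivariant sheaves on $S$.

\begin{lemma}\label{sheaf}
The cohomology sheaves of $\mathcal S$ vanish except in degree $3$, where the cohomology sheaf is equivariantly isomorphic to $\Z_\Lambda$.
\end{lemma}

\begin{proof}
Let $E\subset(\HH\times S)\times S$ be the locally closed union of the sets $({\rm int}\,\sigma)\times D_\sigma$, and let $\pi$ be the projection to the last factor. The filtration by skeleta identifies the cohomology sheaves of $\mathcal S$ with $R^q\pi_!\Z_E$. The set $W=\{\eta=\xi\in\Lambda\}\cong\HH\times\Lambda$ is closed, and $E\cap W$ is open in $W$. So we have equivariant maps $\Z_E\to\Z_{E\cap W}\to\Z_W$. Since $\Gamma$ preserves orientation, $R^q\pi_!\Z_W$ equals $\Z_\Lambda$ for $q=3$ and vanishes otherwise.

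It remains to compare stalks. At $\xi\in\Lambda$ we apply Lemma \ref{stalk} with $C'=C$. At $\xi\in\Omega$ the stalk of $\mathcal S$ is $\mathsf C(\{v\in\mathcal V:\xi\in D_v\})$. Along an infinite directed path in this set we would have $\rho_{x_v}(\xi)\to\infty$, hence $x_v\to\xi$. This is impossible because ${\rm dist}(x_v,C)<4$. By (\ref{nil}) the stalk is acyclic.
\end{proof}

\section{Determinants of transfer operators}

\subsection{Determinant lines.}
For a complex $K$ with finite-dimensional cohomology put $\lambda(K)=\bigotimes_j(\det H^j(K))^{(-1)^j}$. Quasi-isomorphisms and short exact sequences induce isomorphisms of these lines, which are compatible in $3\times3$ diagrams of short exact sequences \cite{KM}. \emph{All equalities between elements of lines are understood up to a factor of modulus one.} A basis and its exterior product are denoted by the same letter.

If $K$ is finite-dimensional then $\lambda(K)=\det K:=\bigotimes_j(\det K^j)^{(-1)^j}$. So an acyclic differential $\partial$ of degree $\pm1$ determines an element $t(\partial)\in\det K$. For $K^0\to K^1$ it is $e\otimes(\partial e)^{-1}$. Suppose that $\partial$ and $h$ are differentials of degrees $1$ and $-1$, that $h$ is acyclic, and that $\partial h+h\partial$ is invertible. Then
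\begin{equation}\label{fin}
\prod_j\det(\partial h+h\partial\,|\,K^j)^{(-1)^{j+1}j}=t(h)/t(\partial).
\end{equation}
Indeed, $K^j=hK^{j+1}\oplus\partial hK^j$, and both sides equal $\prod_j\det(h\partial\,|\,hK^{j+1})^{(-1)^j}$.

If $H^j(K)=H^j_\Z\otimes\C$ for finitely generated groups $H^j_\Z$ with bases $e_j$ modulo torsion, the \emph{integral element} of $\lambda(K)$ is
$$\bz=\bigotimes_j\big(e_j/|{\rm Tors}\,H^j_\Z|\big)^{(-1)^j}.$$
It is multiplicative in long exact sequences. For a finite free complex over $\Z$ it is the element of $\det K$ given by a basis of the complex.

By a \emph{family} we mean a bounded complex $K$ of torsion-free $\C[[s]]$-modules whose cohomology has finite length. It is quasi-isomorphic to a finite free complex, which is acyclic over $\C((s))$. Writing $t(\partial)=s^{-m}(\bt+O(s))$ with $\bt\ne0$, we obtain
$$m(K)\in\Z,\qquad\bt(K)\in\lambda(K/sK).$$
These invariants are additive and multiplicative, respectively, in short exact sequences. Suppose that $K/sK$ has cohomology only in degrees $0$ and $1$, of dimension $k$ in each. Then the free complex can be taken of rank $k$ in these two degrees, with differential $s\beta+O(s^2)$, where $\beta:H^0(K/sK)\to H^1(K/sK)$ is the Bockstein map. Hence
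\begin{equation}\label{Bock}
m=k,\quad\bt=e\otimes(\beta e)^{-1}\ \text{ if $\beta$ is invertible};\qquad m>k\ \text{ otherwise}.
\end{equation}

\subsection{Hyperfunctions on the limit set.}
Let $\mathcal A^p$ be the sheaf of $p$-forms on $S$ with hyperfunction coefficients. These sheaves are flabby, and their de Rham and Dolbeault complexes resolve the constant and the holomorphic functions. The space $A^p_Z$ of sections supported in a compact set $Z$ is dual to the space of real-analytic $(2-p)$-forms near $Z$. With $A^p_\Omega=\mathcal A^p(\Omega)$ we have exact sequences of $\Gamma$-modules
\begin{equation}\label{LSO}
0\to A^p_\Lambda\to A^p_S\to A^p_\Omega\to0.
\end{equation}
We write $A^p(s)$ for $A^p[[s]]$ with the action of $\gamma$ transposed to $\psi\mapsto|\gamma'|^s\gamma^*\psi$, where $|\gamma'|$ is taken in the round metric.

For a module or a complex of modules over $\Gamma$, the symbols $\lambda$, $m$, $\bt$ and the word ``family'' refer to the complex of cochains of the aspherical manifold $M$ with these coefficients. The de Rham complex $A^\bullet_\Lambda$ computes the equivariant cohomology $H_\Gamma^*(S,\Omega;\C)$. So $H_\Gamma^*(S,\Omega;\Z)$ gives an integral element $\bz_\Lambda\in\lambda(A^\bullet_\Lambda)$. The rest of this section proves the following statement.

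\begin{prop}\label{lead}
The modules $A^p_\Lambda(s)$, $p=0,1,2$, are families. If $m_p$ and $\bt_p$ are their invariants, then $R(s)=s^{m_0-m_1+m_2}(R_*+O(s))$, where
$$R_*\cdot\bt_0\otimes\bt_1^{-1}\otimes\bt_2=\bz_\Lambda.$$
\end{prop}

For a flabby equivariant sheaf $\mathcal A$ of complex vector spaces, put $K^j(\mathcal A)={\rm Hom}_\Gamma(\mathcal S^{3-j},\mathcal A)$. Each $\mathcal S^q$ is induced from finitely many sheaves $\Z_D$, and ${\rm Ext}^i(\Z_D,\mathcal A)=H^i_D(S;\mathcal A)=0$ for $i>0$. Lemma \ref{sheaf} therefore gives
\begin{equation}\label{comp}
H^j(K(\mathcal A))={\rm Ext}^j_\Gamma(\Z_\Lambda,\mathcal A)=H^j(\Gamma,A_\Lambda).
\end{equation}
Computing ${\rm Ext}$ by the coinduced Godement resolution realizes (\ref{comp}) as a chain of quasi-isomorphisms between exact functors of $\mathcal A$. Thus (\ref{comp}) respects the action of $\C[[s]]$, reduction modulo $s$ and the filtration by form degree, and we may compute with $K$.

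Fix representatives of the $\Gamma$-orbits in $\mathcal V$. Then $K(\mathcal A)=\bigoplus A_{D_\sigma}$, a finite sum over the simplices whose last vertex is a representative. Let $K_\Z$ be the finite free complex obtained by replacing each $A_{D_\sigma}$ by $\Z$. Since $H^*_D(S;\Z)$ is $\Z$ in degree $2$, the same argument applied to the constant sheaf gives
$$H^j(K_\Z)=H_\Gamma^{j+2}(S,\Omega;\Z).$$
By naturality, this identification is compatible with (\ref{comp}) and with the exact sequence
\begin{equation}\label{res}
0\to K(\mathcal A^0)\xrightarrow{d}K(\mathcal A^1)\xrightarrow{d}K(\mathcal A^2)\xrightarrow{\int}K_\Z\otimes\C\to0.
\end{equation}

\subsection{The trace formula.}
Write the differential of $K$ as $\partial=\partial_0+\partial_1$, where $\partial_1$ deletes the last vertex of a simplex and $\partial_0$ deletes the others. By Lemma \ref{tri}(c), there is an integer matrix $h$ of degree $-1$, preserving the last vertex, with $h^2=0$ and $\partial_0h+h\partial_0=1$. In particular, $h$ is an acyclic differential. The operator
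$$P=1-(\partial h+h\partial)=-(\partial_1h+h\partial_1)$$
commutes with $\partial$ and $h$. It is a sum of terms $M_e\otimes\gamma_e$ over the edges $e:v\to\gamma_ew$ of the finite graph $\Gamma\backslash\mathcal V$. Here $v,w$ are representatives, $M_e$ is an integer matrix independent of $\mathcal A$, and $\gamma_e$ maps $A_{D_w}$ to $A_{D_v}$.

Take $\mathcal A=\mathcal A^p$, with the action twisted by a complex number $s$. For small $\delta>0$ let $U_v$ be the $\delta$-neighbourhood of $D_v$ in the complexification $S\times\overline S$, with respect to $\rho_{x_v}$. By (\ref{nest}), $\gamma_e$ maps $U_w$ into a compact subset of $U_v$. We now use the standard theory of such maps \cite{Ruelle,BJ}. The operators $\psi\mapsto|\gamma_e'|^s\gamma_e^*\psi$ between Bergman spaces of holomorphic $(2-p)$-forms are of trace class and entire in $s$. Their product along a closed path that lifts to a path from $v$ to $\gamma v$ has trace
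$$T_p(\gamma,s)=e^{-s\ell(\gamma)}\,\frac{{\rm tr}\wedge^{2-p}d\gamma}{\det(1-d\gamma)},$$
where $d\gamma$ is the real differential at the attracting fixed point.

We define $\det(1-zP\,|\,K^j)$ as the Fredholm determinant of the transpose of $P$ on these Bergman spaces. It is entire in $(z,s)$ and independent of $\delta$. Put
$$Z_p(s)=\prod_j\det(1-P\,|\,K^j(\mathcal A^p))^{(-1)^{j+1}j}.$$
For a based closed path $\mathbf p=(e_1,\dots,e_k)$ in $\Gamma\backslash\mathcal V$ let $\gamma_{\mathbf p}$ be its conjugacy class, and let
$$w(\mathbf p)=\frac1k\sum_j(-1)^{j+1}j\,{\rm tr}(M_{e_1}\cdots M_{e_k}\,|\,K^j_\Z).$$
By (\ref{mono}), $\ell(\gamma_{\mathbf p})\ge{\rm const}\cdot k$. Hence each $\det(1-P\,|\,K^j)$ tends to $1$ as $\Re s\to\infty$, and for large $\Re s$ we have the absolutely convergent expansion
\begin{equation}\label{paths}
\log Z_p(s)=-\sum_{\mathbf p}w(\mathbf p)\,T_p(\gamma_{\mathbf p},s).
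\end{equation}

\begin{lemma}\label{count}
If $\gamma\in\Gamma$ is primitive and $k\ge1$, then the sum of $w(\mathbf p)$ over the paths of class $\gamma^k$ equals $1/k$.
\end{lemma}

\begin{proof}
Let $C'$ be the axis of $\gamma$, let $\xi$ be its attracting point, and let $Y=Y_4(C',\xi)\subset\mathcal V$. The set $Y$ is finite modulo $\langle\gamma\rangle$. A path of class $\gamma^k$ lifts to a $\gamma^k$-periodic path, uniquely up to the centralizer $\langle\gamma\rangle$. All discs along the lift contain $\xi$. The function $r$ is periodic along it, so $r\le2$ by (\ref{mono}), and the lift lies in $Y$. Thus our paths are the closed paths of winding number $k$ in $\langle\gamma\rangle\backslash Y$. By (\ref{nest}), every closed path in that graph has positive winding number.

Identify $\Z[\langle\gamma\rangle]$ with $\Z[z^{\pm1}]$. By Lemma \ref{stalk}, $\mathsf C(Y)$ is a finite free complex over this ring whose only cohomology is $\Z[z^{\pm1}]/(1-z)$, in degree $3$. Its dual, graded like $K$, is therefore homotopy equivalent to multiplication by $1-z$ from degree $0$ to degree $1$.

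Define $h$ and $P$ on this dual complex as above. Each $\det(1-P)$ is a polynomial in $z$ with constant term $1$, because winding numbers are positive. By (\ref{fin}), the product of these determinants with exponents $(-1)^{j+1}j$ is $1-z$ times a unit $\pm z^i$. Its value at $z=0$ is $1$, so it equals $1-z$. Taking logarithms and comparing the coefficients of $z^k$ proves the lemma.
\end{proof}

Since $\sum_p(-1)^pT_p(\gamma,s)=e^{-s\ell(\gamma)}$, Lemma \ref{count} and (\ref{paths}) give
\begin{equation}\label{RZ}
R(s)=Z_0(s)Z_2(s)/Z_1(s).
\end{equation}
At $s=0$ the same identity for the traces gives, for each $j$,
\begin{equation}\label{Lef}
\prod_p\det(1-zP\,|\,K^j(\mathcal A^p))^{(-1)^p}=\det(1-zP\,|\,K^j_\Z).
\end{equation}

\subsection{Passing to $s=0$.}
For $s$ near $0$ consider, on the Bergman spaces, the Riesz projector for the eigenvalues that tend to $1$ as $s\to0$. Its contour and its rank are independent of $\delta$, because the determinant is. It commutes with the injective restriction maps to smaller $\delta$, and so does the inverse of $1-P$ on its kernel. Both operators therefore act continuously on germs of analytic forms.

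Transposing, we split $K(\mathcal A^p)$, holomorphically in $s$, into a finite-dimensional part $F_p(s)$ and a part on which $1-P=\partial h+h\partial$ is invertible. Both parts are preserved by $\partial$ and $h$, and the second is contractible. Taylor expansion gives the same splitting over $\C[[s]]$. As $1-P$ is invertible for small $s\ne0$, we conclude that $A^p_\Lambda(s)$ is a family, with free model $F_p(s)$. By (\ref{fin}),
\begin{equation}\label{Zp}
Z_p(s)=s^{m_p}\Big(Z_p^{\rm reg}\,\frac{t(h\,|\,F_p(0))}{\bt_p}+O(s)\Big),
\end{equation}
where $Z_p^{\rm reg}\ne0$ is the product defining $Z_p(0)$ with the eigenvalue $1$ of $P$ omitted.

Write $K_\Z\otimes\C=F\oplus F'$, where $F$ is the generalized eigenspace of $P$ for the eigenvalue $1$ and $F'$ is the sum of the other ones. Remove the powers of $1-z$ from (\ref{Lef}), put $z=1$ and use (\ref{fin}). This gives
$$Z_0^{\rm reg}Z_2^{\rm reg}/Z_1^{\rm reg}=t(h\,|\,F')/t(\partial\,|\,F').$$
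At $s=0$ the maps in (\ref{res}) commute with $\partial$ and $h$, so they restrict to an exact sequence
$$0\to F_0(0)\to F_1(0)\to F_2(0)\to F\to0.$$
This sequence identifies $\bigotimes_p(\det F_p(0))^{(-1)^p}$ with $\det F=\lambda(A^\bullet_\Lambda)$, and it takes $\bigotimes_pt(h\,|\,F_p(0))^{(-1)^p}$ to $t(h\,|\,F)$. Now (\ref{RZ}) and (\ref{Zp}) yield
$$R_*\cdot\bt_0\otimes\bt_1^{-1}\otimes\bt_2=t(h\,|\,K_\Z)/t(\partial\,|\,F').$$
Since $h$ is acyclic over $\Z$, the numerator is the element given by a basis of $K_\Z$. Division by $t(\partial\,|\,F')$ is the canonical isomorphism of $\det(K_\Z\otimes\C)$ with $\det F$. So the right-hand side is $\bz_\Lambda$, and Proposition \ref{lead} is proved.

\section{Determinants of cohomology with supports in the limit set}

\subsection{Forms of degree zero.}
The group $\Gamma$ acts freely and properly on $\Omega$, and the sheaves $\mathcal A^p$ are flabby. Hence $H^*(\Gamma,A^p_\Omega)$ is the space of hyperfunction $p$-forms on $\Sigma$, placed in degree $0$. By Helgason's theorem \cite{Hel}, the Poisson transform
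$$\mathcal Pf(x)=\frac1{4\pi}\int_Sf\rho_x^2\,dA$$
is an equivariant bijection from $A^0_S$ onto the harmonic functions on $\HH$. If $f$ equals a constant $k$ near a point $z\in\C$, then
\begin{equation}\label{asy}
\mathcal Pf(z,t)=k+\frac{t^2}\pi\int\frac{f(\xi)-k}{|z-\xi|^4}\,dA(\xi)+O(t^4),
\end{equation}
and this expansion can be differentiated. The next lemma belongs to the theory of \cite{BO}; we include its short proof.

\begin{lemma}\label{zero}
$H^*(\Gamma,A^0_\Lambda)=0$. In particular, $m_0=0$ and $\bt_0=1$.
\end{lemma}

\begin{proof}
The Laplacian is surjective on smooth functions on each of the noncompact manifolds $\HH$ and $X$ (Malgrange's theorem), and $C^\infty(\HH)$ has no higher $\Gamma$-cohomology. Hence $H^j(\Gamma,A_S^0)=0$ for $j>0$. By (\ref{LSO}), it remains to show that restriction from $S$ to $\Omega$ is bijective on invariant hyperfunctions.

If an invariant $f$ vanishes on $\Omega$, then $\mathcal Pf$ is a harmonic function on $X$ that tends to $0$ at $\Sigma$, by (\ref{asy}). So $f=0$.

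Conversely, by flabbiness an invariant hyperfunction on $\Omega$ is a locally finite sum $\sum\gamma f_0$, where $f_0$ has compact support $Z\subset\Omega$. On a neighbourhood of $Z$ one has $\sum\sup|\gamma'|^2<\infty$. Let $I\subset\Gamma$, and let $\psi$ be an analytic $2$-form near the closure $Z_I$ of $\bigcup_{\gamma\in I}\gamma Z$. The forms $\gamma^*\psi$, $\gamma\in I$, extend to a fixed complex neighbourhood of $Z$ and are $O(\sup|\gamma'|^2)$ there. Thus $\sum_{\gamma\in I}\gamma f_0$ converges in $A^0_{Z_I}$. Taking $I=\Gamma$ gives an invariant element of $A^0_S$. Taking for $I$ the complements of finite sets shows that it has the required restriction.
\end{proof}

\subsection{Splitting of the integral element.}
Put $J_0=-\frac12d\star d=-i\partial\dbar$; from now on $\partial$ and $\dbar$ are the Dolbeault operators. For $\diamond=\Lambda,S,\Omega$ consider the following complexes in degrees $0$ and $1$:
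$$\mathsf O_\diamond=[A^0_\diamond\xrightarrow{\dbar}A^{0,1}_\diamond],\qquad\overline{\mathsf O}_\diamond=[A^0_\diamond\xrightarrow{\partial}A^{1,0}_\diamond],\qquad\mathsf H_\diamond=[A^0_\diamond\xrightarrow{J_0}A^2_\diamond].$$
The maps $(f_1,f_2)\mapsto i(f_1-f_2)$ and $(\nu_1,\nu_2)\mapsto d(\nu_1+\nu_2)$ define a morphism $\mathsf O_\diamond\oplus\overline{\mathsf O}_\diamond\to\mathsf H_\diamond$. The de Rham complex embeds quasi-isomorphically in its shifted cone, by $f\mapsto(f,f)$ in degree $0$. Therefore
\begin{equation}\label{split}
\lambda(A^\bullet_\diamond)=\lambda(\mathsf O_\diamond)\otimes\lambda(\overline{\mathsf O}_\diamond)\otimes\lambda(\mathsf H_\diamond)^{-1},
\end{equation}
compatibly with (\ref{LSO}). We examine the three cases.

For $\diamond=\Lambda$, Lemma \ref{zero} allows us to drop all the terms $A^0_\Lambda$. Thus $\lambda(\mathsf O_\Lambda)=\lambda(A_\Lambda^{0,1})^{-1}$ and $\lambda(\mathsf H_\Lambda)=\lambda(A_\Lambda^2)^{-1}$, and (\ref{split}) is the identification used in Proposition \ref{lead}.

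For $\diamond=S$, all the cohomology modules of our complexes are trivial modules $\C$. They are the constants in degree $0$ and, for $A_S^\bullet$ and $\mathsf H_S$, the top cohomology given by $\int_S$. Let $\bz_M$ be the integral element of $M$. Then $\bz_M\in\lambda(\mathsf O_S)$ and $\mathbf 1:=\bz_M\otimes\bz_M^{-1}\in\lambda(\mathsf H_S)$. By the Gysin sequence, the integral element of $H^*_\Gamma(S;\Z)$ is $\bz_S=\bz_M\otimes\bz_M$. The maps induced on cohomology modules are unimodular, so (\ref{split}) takes $\bz_S$ to $\bz_M\otimes\bz_M\otimes\mathbf 1^{-1}$.

For $\diamond=\Omega$, the cohomology is $H^0(\Sigma)$ and $H^{0,1}(\Sigma)$ for $\mathsf O_\Omega$, and it is $H^0(\Sigma)$ and $H^2(\Sigma)$ for $\mathsf H_\Omega$. Let $\epsilon_j$ be a basis of $H^j(\Sigma;\Z)$, and let $\theta$ be an orthonormal basis of $H^{0,1}(\Sigma)$ for the Hodge inner product. The Gram determinant of $\epsilon_1$ is $1$, since the intersection form is unimodular and $\det\star=1$. Hence $\epsilon_1=\theta\otimes\overline\theta$, and (\ref{split}) takes $\bz_\Sigma$ to $(\epsilon_0/\theta)\otimes(\epsilon_0/\overline\theta)\otimes(\epsilon_0/\epsilon_2)^{-1}$.

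Since $\bz_S=\bz_\Lambda\otimes\bz_\Sigma$, we obtain
\begin{equation}\label{zab}
\bz_\Lambda=\mathbf a\otimes\overline{\mathbf a}\otimes\mathbf b^{-1},\qquad
\mathbf a=\frac{\bz_M}{\epsilon_0/\theta}\in\lambda(\mathsf O_\Lambda),\qquad
\mathbf b=\frac{\mathbf 1}{\epsilon_0/\epsilon_2}\in\lambda(\mathsf H_\Lambda).
\end{equation}

\subsection{Forms of degree one: periods.}
The long exact sequence of $\mathsf O_\Lambda\to\mathsf O_S\to\mathsf O_\Omega$ reads
\begin{multline}\label{LES}
0\to H^0(M)\to H^0(\Sigma)\to H^0(\Gamma,A_\Lambda^{0,1})\to H^1(M)\\
\to H^{0,1}(\Sigma)\to H^1(\Gamma,A_\Lambda^{0,1})\to H^2(M)\to0,
\end{multline}
and the higher cohomology of $A_\Lambda^{0,1}$ vanishes.

The lattice $L$ has index $\iota=|{\rm Tors}\,(H^1(\Sigma;\Z)/L)|$ in the lattice of integral classes with zero $a$-periods. By Riemann's bilinear relations, the latter lattice has Gram matrix $(\Im\B)^{-1}$. It is isotropic, so taking $(0,1)$-parts halves inner products. Therefore the $(0,1)$-parts of a basis $e_L$ of $L$ form a basis of $H^{0,1}(\Sigma)$, and
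$$e_L^{0,1}=\iota\,(2^g\det\Im\B)^{-1/2}\,\theta.$$
In particular, (\ref{LES}) gives $H^1(\Gamma,A_\Lambda^{0,1})=H^2(M)$.

A class in $H^1(M,\Sigma)$ is a locally constant function $\phi$ on $\Omega$, taken modulo constants, such that each $\gamma\phi-\phi$ is a constant. By Lemma \ref{zero}, $\phi$ has a unique extension $f\in A^0_S$ such that the $\gamma f-f$ are the same constants. By (\ref{asy}), $\omega=d\mathcal Pf$ is the $L^2$ harmonic form on $X$ representing this class. The map $\phi\mapsto\dbar f$ is compatible, up to signs, with (\ref{LES}) and with the exact sequence of free abelian groups
$$0\to H^0(M;\Z)\to H^0(\Sigma;\Z)\to H^1(M,\Sigma;\Z)\to H^1(M;\Z)\to L\to0.$$
By the five lemma it identifies $H^1(M,\Sigma)$ with $H^0(\Gamma,A_\Lambda^{0,1})$. Let $e$ and $e'$ be bases of $H^1(M,\Sigma;\Z)$ and $H^2(M;\Z)/{\rm Tors}$. Comparing the two sequences, and using ${\rm Tors}\,H^2(M;\Z)\cong{\rm Tors}\,H_1(M;\Z)$, we find
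\begin{equation}\label{a}
\mathbf a=\tau^{-1}(2^g\det\Im\B)^{1/2}\;e^{-1}\otimes e'.
\end{equation}

To compute the Bockstein map we use the invariant double form $\mathbf k=d_x\partial_\xi\log\rho_x(\xi)$. It defines an equivariant map
$$\mathcal Q_s\nu={\rm const}\int_S\rho_x^s\,\mathbf k\wedge\nu$$
from $A_S^{0,1}(s)$ to power series of $1$-forms on $\HH$; here $\rho_x$ is measured against the round metric. Since $\rho_x$ has curvature $1$, the form $\dbar_\xi\mathbf k$ is a nonzero constant multiple of $d_x(\rho_x^2\,dA)$. So the constant can be chosen to give $\mathcal Q_0\dbar=d\mathcal P$. At $\xi=\infty$ the form $\rho_x^s\mathbf k$ is a multiple of $t^sdz$, and $\star dz=i\,t^{-1}dt\wedge dz$. By invariance,
$$d\mathcal Q_s=-is\star\mathcal Q_s.$$

Let $\nu=\dbar f$ be as above. Its Bockstein image is represented by the cocycle $c_\gamma$ defined by $\gamma\nu-\nu=sc_\gamma+O(s^2)$ in $A_\Lambda^{0,1}(s)$. Writing $\mathcal Q_s\nu=\omega+s\omega'+O(s^2)$, we get
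$$\mathcal Q_0c_\gamma=\gamma\omega'-\omega',\qquad d\omega'=-i\star\omega.$$
The last map in (\ref{LES}) comes from the connecting map of $0\to\C\to A^0_S\to A^{0,1}_S\to0$. The pair $(\mathcal P,\mathcal Q_0)$ sends this sequence to that of constants, smooth functions and closed $1$-forms on $\HH$. Hence the image of $c$ in $H^2(M)$ is the de Rham class $\pm[d\omega']$. That is, $\beta[\omega]=\pm i[\star\omega]$.

The bases $e$ and $e'$ can be taken Poincar\'e dual, and then the matrix of $\beta$ is $\pm i\mathscr G$. We apply (\ref{Bock}) to $A_\Lambda^{0,1}(s)$ and to its conjugate $A_\Lambda^{1,0}(s)$, and combine the result with (\ref{a}):
\begin{equation}\label{one}
m_1=2b,\qquad\mathbf a\otimes\overline{\mathbf a}=\frac{2^g\det\Im\B}{(\tau\det\mathscr G)^2}\;\bt_1^{-1}.
\end{equation}

\subsection{Forms of degree two: capacitances.}
Let $dA_0$ be the area form of the unit sphere. We deform $J_0$ to the Knapp--Stein intertwining operator (see \cite{Br}), normalized by
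$$J_sf=\frac{\Gamma(l+2-s)}{2\,\Gamma(l+s)}\,f\,dA_0$$
on spherical harmonics of degree $l$. It is a M\"obius-equivariant map $A^0_S(-s)\to A^2_S(s)$. Off the diagonal its kernel, in terms of the chordal distance, is
\begin{equation}\label{ker}
\frac{4^{1-s}\,\Gamma(2-s)}{2\pi\,\Gamma(s-1)}\,|\xi-\xi'|^{2s-4}=-\frac{2s}\pi\,|\xi-\xi'|^{-4}+O(s^2).
\end{equation}
Put
$$\mathsf H_S(s)=[A^0_S(-s)\xrightarrow{J_s}A^2_S(s)],\qquad\mathsf N=[A^0_S(-s)\xrightarrow{J_s|_\Omega}A^2_\Omega(s)].$$
There is an exact sequence
\begin{equation}\label{tri2}
0\to A^2_\Lambda(s)[-1]\to\mathsf H_S(s)\to\mathsf N\to0.
\end{equation}
By Lemma \ref{zero}, its reduction modulo $s$ maps to $0\to\mathsf H_\Lambda\to\mathsf H_S\to\mathsf H_\Omega\to0$ by isomorphisms in $\Gamma$-cohomology.

We begin with $\mathsf H_S(s)$. The operator $J_s$ is invertible on the harmonics of degrees $l\ge1$, and $J_s1=\frac12(s+O(s^2))\,dA_0$. So $J_s$ is injective, and its cokernel is the trivial module $\C$, through $\mu\mapsto\int\mu|_{s=0}$. The same is true of the complex $[\C[[s]]\xrightarrow{2\pi s}\C[[s]]]$ with trivial action. The fibre product of the two complexes over $\C$ maps quasi-isomorphically onto each of them. Modulo $s$, the induced identification is the identity on both cohomology modules $\C$, because in both complexes the Bockstein image of the constant $1$ is $2\pi$. Hence
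\begin{equation}\label{HS}
m(\mathsf H_S(s))=\chi(M)=n-g,\qquad\bt(\mathsf H_S(s))=(2\pi)^{g-n}\,\mathbf 1.
\end{equation}

By (\ref{tri2}), $\mathsf N$ is a family too. The cohomology of its reduction is $H^0(\Sigma)$ in degree $0$ and $H^2(\Sigma)$ in degree $1$.

\begin{lemma}\label{cap}
In the standard bases, the Bockstein map of $\mathsf N$ has the matrix $\mathscr C-2\pi\,{\rm diag}(g_i-1)$.
\end{lemma}

\begin{proof}
Choose a real-analytic conformal metric on $\Sigma$, and write its length element on $\Omega$ as $e^w$ times the round one. Let $\phi_j$ be the indicator function of the preimage of $\Sigma_j$. Then $\phi_je^{sw}$ is invariant in $A^0_\Omega(-s)$. By Lemma \ref{zero} it extends, modulo $s^2$, to an invariant element $f+sf'$ of $A_S^0(-s)$. Here $\mathcal Pf=u_j$, so $f$ is a bounded function. The Bockstein image of $\phi_j$ is the invariant $2$-form
$$\mu=(\dot Jf+J_0f')|_\Omega,\qquad\dot J=\frac{dJ_s}{ds}\Big|_{s=0}.$$
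Over $\Sigma_i$ we have $f=k:=\delta_{ij}$ and $f'=kw$. Hence
$$\mu=\frac k2\,(dA_0-d\star dw)+\dot J(f-k).$$
The bracket is the curvature form of the metric on $\Sigma$. So the first term integrates over $\Sigma_i$ to $2\pi(1-g_i)\delta_{ij}$.

The expression $|z-\xi|^{-4}dA(z)\,dA(\xi)$ is the same in the round and the flat metric. By (\ref{ker}) and (\ref{asy}), the second term therefore equals
$$-\frac2\pi\Big(\int\frac{f(\xi)-k}{|z-\xi|^4}\,dA(\xi)\Big)dA(z)=\lim_{t\to0}\,(-t\partial_tu_j)\,\frac{dA(z)}{t^2}.$$
Its integral over $\Sigma_i$ is the outward flux of $u_j$ through the $i$-th end of $X$, which is $\mathscr C_{ij}$ by Green's formula.
\end{proof}

Put $\Delta=\det\big(\mathscr C/2\pi-{\rm diag}(g_i-1)\big)$. From (\ref{tri2}) and (\ref{HS}) we have
$$m_2=m(\mathsf N)+g-n,\qquad\bt_2^{-1}\otimes\bt(\mathsf N)=(2\pi)^{g-n}\,\mathbf 1.$$
If $\Delta=0$, then $m(\mathsf N)>n$ by Lemma \ref{cap} and (\ref{Bock}). Otherwise $m(\mathsf N)=n$ and $\bt(\mathsf N)=(2\pi)^{-n}\Delta^{-1}\epsilon_0/\epsilon_2$. Thus
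\begin{equation}\label{two}
m_2>g\ \text{ if }\Delta=0;\qquad m_2=g,\quad\mathbf b^{-1}=(2\pi)^g\Delta\,\bt_2\ \text{ if }\Delta\ne0.
\end{equation}

\section{The leading term of the Ruelle zeta function}

We combine Proposition \ref{lead} with Lemma \ref{zero} and formulas (\ref{zab}), (\ref{one}), (\ref{two}). If $\Delta=0$, the order of $R$ at $0$ exceeds $g-2b$. If $\Delta\ne0$, the order equals $g-2b$ and
$$|R_*|=\frac{2^g\det\Im\B}{(\tau\det\mathscr G)^2}\,(2\pi)^g\,|\Delta|.$$
As $R$ is real on the real axis, this proves Theorem \ref{main}. For a Schottky group $M$ is a handlebody, so $n=1$, $b=0$, $\tau=1$ and $\mathscr C=0$. This gives Corollary \ref{Schottky}.

Now let $\Gamma$ be quasi-Fuchsian. Then $n=2$, $g=2g_0$, $b=1$, $\tau=1$ and $u_1+u_2=1$. Hence
$$\det\mathscr G=\mathscr C_{11}=2\pi(g_0-1)\kappa,\qquad\Delta=(g_0-1)^2(1-2\kappa).$$
The lattice $L$ is the diagonal in $H^1(\Sigma_+;\Z)\oplus H^1(\Sigma_-;\Z)$. If $G_\pm$ are the Hodge Gram matrices of $\Sigma_\pm$ in the common basis, then
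$$\frac1{\det\Im\B}=\det(G_++G_-)=\frac{|\det(\B_+-\overline\B_-)|^2}{\det\Im\B_+\det\Im\B_-}.$$
To verify the last equality, note that both sides are invariant under ${\rm Sp}(2g_0,\mathbb R)$. We may therefore take $\B_+=iI$ and $\B_-=i\,{\rm diag}(y_k)$, when both sides equal $\prod(1+y_k)^2/y_k$. Substitution into (\ref{MAIN}) gives the formula of Corollary \ref{QF}.

It remains to study $\kappa$. The number $\mathscr C_{11}$ is the infimum of the Dirichlet integrals of the functions equal to $1$ near one end of $X$ and to $0$ near the other. Nearby quasi-Fuchsian manifolds are bi-Lipschitz with constant close to $1$ (see \cite{Mc}), so $\kappa$ is continuous on quasi-Fuchsian space, which is connected. For a Fuchsian group $u_1=(1+\tanh r)/2$, where $r$ is the signed distance to the totally geodesic surface, and $\kappa=1$.

On the other hand, let $\psi$ be a pseudo-Anosov mapping class and let $\Sigma_0$ be a marked surface. The quasi-Fuchsian manifolds of the pairs $(\psi^k\Sigma_0,\psi^{-k}\Sigma_0)$ converge strongly to the infinite cyclic cover of the hyperbolic mapping torus of $\psi$ (Thurston; see \cite[Chapter 3]{Mc}). On this cover, a function that passes from $0$ to $1$ in equal steps across $N$ fundamental domains has Dirichlet integral $O(1/N)$. For large $k$ this block of $N$ domains embeds almost isometrically in the $k$-th manifold. The embedding is a homotopy equivalence, so the block separates the two ends. Thus $\kappa\to0$ as $k\to\infty$, and $\kappa$ takes all values in $(0,1]$. This completes the proof of Corollary \ref{QF}.

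\begin{rem}
By Lemma \ref{count}, $Z_2(s)$ is the Selberg zeta function
$$\prod_\gamma\prod_{k,l\ge0}\big(1-q_\gamma^k\,\overline q_\gamma^{\,l}\,|q_\gamma|^s\big),$$
where $q_\gamma$ is the multiplier of $\gamma$ at its attracting point. So (\ref{two}) also shows that the Selberg zeta function vanishes at $0$ to order at least the total genus $g$ of the conformal boundary, with equality if and only if $\Delta\ne0$.
\end{rem}

\end{document}
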